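\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\tot}{\operatorname{sum}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Large deviations and a polylogarithmic error term for the longest cycle in a sparse random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_{c,n}$ be the length of the longest cycle in $G_{n,c/n}$. It is known that $L_{c,n}/n$ converges to a constant $f(c)$. We prove a large deviation principle for $L_{c,n}/n$, for every $c>0$. The rate function is given by a variational formula, is continuous, and is strictly monotone on each side of $f(c)$. We also show that for every $c>1$, w.h.p.\ $L_{c,n}$ is within $O(\log^{13}n)$ of the value of a simple linear program, and that a cycle this close to optimal can be found in polynomial time.
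\end{abstract}

\section{Introduction}
Let $L(G)$ be the length of a longest cycle in a graph $G$, and let $L_{c,n}=L(G_{n,p})$, where $p=c/n$ and $c$ is constant. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} showed that $L_{c,n}$ is w.h.p.\ linear in $n$ when $c>1$, and Frieze \cite{Fr} found the leading term of $1-L_{c,n}/n$ as $c\to\infty$. Anastos and Frieze \cite{AF} proved two theorems for sufficiently large $c$. One expresses $L_{c,n}$, up to $o(n)$, as an efficiently computable parameter of the graph. The other says that $L_{c,n}/n$ converges a.s.\ to a constant $f(c)$. Anastos \cite{A} extended both to $c\geq20$ and made the first exact. In the same range Anastos, Erde, Kang and Pfenninger \cite{AEKP} proved a central limit theorem. Very recently Bai, Wu and Yan \cite{BWY} showed that the limit $f(c)$ exists for all $c$ and is continuous, as Erd\H{o}s had conjectured.

We sharpen both theorems of \cite{AF} over the whole range of $c$. Our main result replaces the scaling limit by a large deviation principle. We know of no earlier result of this kind for any $c$.

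The statement uses local limits. For a finite graph $G$, let $U(G)$ be the law of the component of a uniformly random root. We give laws on rooted, connected, locally finite graphs the topology of local weak convergence, and write $d(\rho)$ for the mean degree of the root. Bordenave and Caputo \cite{BC} proved that $U(G_{n,c/n})$ satisfies a large deviation principle with speed $n$ and rate function
\begin{equation}\label{BCrate}
R_c(\rho)=\frac c2-\frac{d(\rho)}2\log c-\Sigma(\rho),
\end{equation}
where the entropy $\Sigma(\rho)$ does not depend on $c$. The level sets of $R_c$ are compact. If $R_c(\rho)<\infty$, then $\rho$ is a limit of finite graphs, is carried by trees, and has $d(\rho)<\infty$. The only zero of $R_c$ is the law $\GW_c$ of the Poisson$(c)$ Galton--Watson tree.

\medskip\noindent{\bf Notation 1:} Following \cite{BWY}, for an integer $K\geq2$ let $F_K(G)$ be the maximum, over collections of vertex disjoint cycles and paths in $G$, of the number of vertices covered minus $2K$ times the number of paths. Then $F_K\geq L$, and $F_K$ is additive over components and non-increasing in $K$. Deleting an edge lowers it by at most $2K$, and deleting a vertex by at most $2K+1$. If $U(G_n)\to\rho$, then $F_K(G_n)/|V(G_n)|$ has a limit $\lambda_K(\rho)$ (Lemma \ref{local}). We put
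\[
\lambda(\rho)=\inf_K\lambda_K(\rho).
\]
In this notation, \cite{BWY} shows that $f(c)=\lambda(\GW_c)$.

\medskip
The local limit alone does not determine $L_{c,n}$ on the exponential scale. With probability $e^{-\Theta(n)}$ the graph falls into several large pieces, and a cycle can use only one of them. The same effect appears in O'Connell's work \cite{OC} on the largest component.

\medskip\noindent{\bf Notation 2:} A {\em profile} is a finite sequence $\Pi=(a_j,\rho_j)_{0\leq j\leq q}$, with $a_j>0$, $\sum a_j=1$ and $R_c(\rho_j)<\infty$, in which $\rho_1,\ldots,\rho_q$ are carried by infinite trees. We let
\[
\cost(\Pi)=\sum_{j=0}^q a_j\left[R_c(\rho_j)+\left(\frac{d(\rho_j)}2-1\right)\log\frac1{a_j}\right].
\]
We write $\max(\Pi)$ and $\tot(\Pi)$ for the maximum and the sum of the numbers $a_j\lambda(\rho_j)$. Finally,
\[
I^+(x)=\inf\{R_c(\rho):\lambda(\rho)\geq x\},\qquad I^-(x)=\inf\{\cost(\Pi):\max(\Pi)\leq x\}.
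\]

\begin{theorem}\label{ldp}
Let $c>0$ be constant.
\begin{enumerate}[(a)]
\item For every $0<x\leq1$,
\[
\Pr(L_{c,n}\geq xn)=e^{-I^+(x)n+o(n)},\qquad \Pr(L_{c,n}\leq xn)=e^{-I^-(x)n+o(n)}.
\]
\item The function $I=\max\{I^-,I^+\}$ extends to a finite continuous function on $[0,1]$. It vanishes at $f(c)$, decreases strictly on $[0,f(c)]$ and increases strictly on $[f(c),1]$. For all $0\leq x<y\leq 1$,
\[
\lim_{n\to\infty}\frac1n\log\Pr(xn\leq L_{c,n}\leq yn)=-\min_{[x,y]}I.
\]
\end{enumerate}
The same statements hold for the length of the longest path.
\end{theorem}

Taking $x=1$ in (a) gives the exponential rate of the probability that $G_{n,c/n}$ is Hamiltonian.

The lower tail is the harder one. Long paths are usually joined into a cycle by sprinkling, but no independent edges are left once we condition on having no long cycle. We use the following statement about all subgraphs of $G_{n,p}$ instead. Call a subgraph $B$ {\em $(\eta,\gamma)$-connected} if every partition of $V(B)$ into two sets of size at least $\eta n$ is crossed by at least $\gamma n$ edges of $B$.

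\begin{theorem}\label{link}
For all $c,A,\eta,\gamma>0$ there is $K$ such that, for large $n$, with probability at least $1-e^{-An}$ every $(\eta,\gamma)$-connected subgraph $B$ of $G_{n,c/n}$ satisfies
\[
L(B)\geq F_K(B)-40\eta n.
\]
\end{theorem}

Our last theorem concerns typical behaviour. Let $\Lambda(G)$ be the maximum of $\sum_e y_e$ over non-negative vectors $(y_e)_{e\in E(G)}$ with
\begin{equation}\label{LP}
2y_e\leq\sum_{e'\ni v}y_{e'}\leq2\qquad\text{for every vertex $v$ and every edge $e\ni v$.}
\end{equation}
Every union of disjoint cycles is feasible, so $L(G)\leq\Lambda(G)$.

\begin{theorem}\label{lp}
Let $c>1$ be constant and $G=G_{n,c/n}$. Then w.h.p.
\[
L(G)=\Lambda(G)-O(\log^{13}n).
\]
Moreover, a randomized polynomial time algorithm w.h.p.\ finds a cycle of length $\Lambda(G)-O(\log^{13}n)$.
\end{theorem}

For $c\geq20$ the formula of \cite{A} is more precise. For $1<c<20$ the results of \cite{BWY} determine $L(G)$ up to $o(n)$.

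\section{Proof of Theorem \ref{link}}
We group the vertices of $B$ into connected cells of bounded size and regularize the graph of cells. This is a simple form of the sparse regularity lemma of Kohayakawa and R\"odl (see \cite{Ko}), with an entropy potential as in Fox \cite{Fox}. We then use the depth first search argument of Ben-Eliezer, Krivelevich and Sudakov \cite{BKS}. We may assume that $\eta,\gamma<1/10$.

\subsection{Properties of $G_{n,p}$}
\begin{lemma}\label{props}
There are $D\geq1$, $\Delta\geq2$ and $C$, depending only on $c,A,\gamma$, with the following property. For all fixed $q_0$, $M\geq\log(q_0+1)$ and $K$, and all large $n$, with probability at least $1-e^{-An}$ the graph $G=G_{n,p}$ satisfies:
\begin{enumerate}[{\bf P1}]
\item It has at most $Dn$ edges, and at most $\gamma n/8$ of them meet a vertex of degree more than $\Delta$.
\item It has fewer than $n/K$ vertex disjoint cycles of length at most $K$.
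\item Take vertex disjoint trees in $G$, each with at least $M$ vertices, and group them into $q\leq q_0$ classes with vertex sets $U_1,\ldots,U_q$. Take any set of edges of $G$ not in the trees. Let $e_{ij}$ count the ordered pairs in $U_i\times U_j$ that form such an edge. Then
\[
\Psi:=\sum_{i,j}e_{ij}\log\frac{n\,e_{ij}}{|U_i||U_j|}\leq Cn.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The Chernoff bound gives $D$. At most $\beta n$ vertices then have degree above $\Delta$, where $\beta=2D/\Delta$. Some set of this size meets $\gamma n/8$ edges with probability at most $2^n(8ec\beta/\gamma)^{\gamma n/8}$. This gives {\bf P1} for large $\Delta$.

The expected number of sets of $t$ disjoint cycles of length at most $K$ is at most $(\sum_{j\leq K}c^j)^t/t!$. For $t\geq n/K$ this is superexponentially small, giving {\bf P2}.

For {\bf P3}, fix the numbers $n_i=|U_i|=\nu_in$ and $e_{ij}$, with $E=\sum e_{ij}\leq2Dn$. There are polynomially many choices. The sets $U_i$ can be chosen in at most $2^n\prod\nu_i^{-n_i}$ ways. The expected number of spanning forests of $U_i$ with at most $n_i/M$ trees is at most
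\[
\sum_{t\leq n_i/M}\binom{n_i}{t}(n_ip)^{n_i-t}\leq(1+c)^{n_i}\nu_i^{n_i-n_i/M}.
\]
Since $\prod\nu_i^{-n_i/M}\leq(q_0+1)^{n/M}\leq e^n$, the expected number of choices for the sets and forests is at most $(2e(1+c))^n$. Given these, the other required edges exist with probability at most
\[
\prod_{i,j}\left(\frac{ep\,n_in_j}{e_{ij}}\right)^{e_{ij}/2}=(ec)^{E/2}e^{-\Psi/2}.
\]
So {\bf P3} follows for $C$ large in terms of $c,A,D$.
\end{proof}

A collection attaining $F_K(B)\geq0$ has at most $n/(2K)$ paths and at most $n/K$ cycles longer than $K$. So under {\bf P2}, for every subgraph $B$,
\begin{equation}\label{fewpaths}
\text{$B$ has at most $3n/K$ disjoint paths that cover at least $F_K(B)$ vertices.}
\end{equation}
We set
\[
k=\lceil8D/\gamma\rceil,\qquad N=\lceil32k\Delta^{k+1}/(\eta\gamma)\rceil,\qquad \e=\eta/N.
\]
The constant $q_0$ is defined in Section \ref{holes} and depends only on the constants chosen so far. We then take $M=\lceil\log(q_0+1)\rceil$ and $K=\lceil3N^2M/\eta\rceil$. From now on $G$ satisfies {\bf P1}--{\bf P3}, and $B$ is $(\eta,\gamma)$-connected with $F_K(B)\geq40\eta n$.

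\subsection{Cells and classes}\label{holes}
By \eqref{fewpaths} there are disjoint paths in $B$ with exactly $N^2M$ vertices each, covering a set $W$ with $|W|\geq F_K(B)-\eta n$. We call them {\em strands}, and divide each into $N^2$ {\em segments} of $M$ vertices.

Delete from $B$ every non-strand edge that meets a vertex of degree more than $\Delta$ in $G$. The maximum degree is now at most $\Delta$. For some $r<k$, at most $\gamma n/8$ edges join the vertices at distance $r$ from $W$ to those at distance $r+1$. Delete these too, and call the result $B_0$. Grow a breadth first forest from $W$ in $B_0$. A {\em cell} is a segment together with the trees rooted in it. The cells are disjoint trees with between $M$ and $\Delta^kM$ vertices, and no edge of $B_0$ leaves their union.

Consider a partition of the cells into classes $\cV_1,\ldots,\cV_q$. A pair of distinct classes has a {\em hole} if there are $X\subseteq\cV_i$ and $Y\subseteq\cV_j$, with $|X|\geq\e|\cV_i|$ and $|Y|\geq\e|\cV_j|$, such that no edge of $B_0$ joins a cell of $X$ to a cell of $Y$.

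\begin{lemma}\label{reg}
There is a partition into at most $q_0$ classes, each of at most $\eta n/M$ cells, such that at most $\gamma n/8$ edges of $B_0$ join pairs of classes with a hole.
\end{lemma}
\begin{proof}
Let $\mu_i=M|\cV_i|/n$, define $e_{ij}$ from the edges of $B_0$ between distinct cells, and put
\[
\Phi=\sum_{i,j}e_{ij}\log\frac{e_{ij}}{n\mu_i\mu_j}.
\]
By the log-sum inequality, $\Phi\geq-n$, and refining the partition does not decrease the contribution of any pair $(i,j)$. If the refinement separates a hole $X,Y$ from the rest of $\cV_i,\cV_j$, then that contribution grows by at least $e_{ij}\log(1/(1-\e^2))\geq\e^2e_{ij}$. Class $i$ has at most $\Delta^k\mu_in$ vertices. So while $q\leq q_0$, {\bf P3} gives $\Phi\leq C'n$, where $C'=C+4Dk\log\Delta$.

Start with at most $\lceil2/\eta\rceil$ classes of at most $\eta n/M$ cells. As long as the conclusion fails, refine by one hole for each pair that has one. A step replaces $q$ by at most $q2^q$ and raises $\Phi$ by at least $\e^2\gamma n/8$. Let $q_0$ be the resulting bound on $q$ after $\lceil8(C'+2)/(\e^2\gamma)\rceil$ steps. The process stops before then.
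\end{proof}

Fix this partition, and call a class {\em large} if it has at least $\sqrt n$ cells.

\subsection{Joining the strands}\label{join}
Declare each strand {\em spare} with probability $\eta$, independently. In every other strand, skip an initial number of segments chosen uniformly from $\{0,\ldots,N-1\}$, and cut out $N-1$ consecutive {\em chains} of $N$ segments. The cell of the first segment of a chain is its {\em tail}, and the cell of the last is its {\em head}. Cells of spare strands are called spare.

A given cell is a head with probability at most $1/N$, and likewise a tail. By Chebyshev's inequality we can fix an outcome in which at most a $2\eta$ fraction of the strands are spare, and every large class $\cV_i$ contains at least $\eta|\cV_i|/2$ spare cells, at most $2|\cV_i|/N$ heads and at most $2|\cV_i|/N$ tails. The inner segments of the chains then cover at least
\begin{equation}\label{inner}
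(1-2\eta)(1-3/N)|W|\geq F_K(B)-4\eta n
\end{equation}
vertices.

Spare cells will gradually be marked as used. A {\em link} from one chain to another is a sequence of distinct cells, consecutive ones adjacent in $B_0$, that leads from the head of the first chain to the tail of the second through at most $k$ unused spare cells. Let $z=\lceil8\eta n/(NM)\rceil$.

\begin{lemma}\label{linkexists}
Suppose that at most $kn/(NM)$ spare cells are used. If $X,Y$ are disjoint sets of $z$ chains, then there is a link from a chain of $X$ to a chain of $Y$.
\end{lemma}
\begin{proof}
Call a large class {\em $X$-rich} if at least an $\e$ fraction of its cells are heads of chains in $X$. At most $\e n/M+q_0\sqrt n\leq2\eta n/(NM)$ of these heads lie in other classes. Hence the $X$-rich classes contain at least $3\eta n/M$ cells. The same holds for the $Y$-rich classes, defined using tails. As each class has at most $\eta n/M$ cells, there are disjoint families of $X$-rich and of $Y$-rich classes whose vertex sets $W_X,W_Y$ both have size at least $\eta n$.

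Call $\cV_i$ {\em exhausted} if more than $\eta|\cV_i|/4$ of its cells are used. Such classes contain at most $4kn/(\eta NM)$ cells, and so meet at most $4k\Delta^{k+1}n/(\eta N)\leq\gamma n/8$ edges. Delete these edges from $B_0$. Delete also the edges between pairs with a hole, and the $o(n)$ edges meeting classes that are not large. In all, fewer than $3\gamma n/4$ edges of $B$ have been deleted. So at least $\gamma n/4$ remaining edges leave any ball around $W_X$ that misses $W_Y$. By {\bf P1}, a path of length at most $k$ joins $W_X$ to $W_Y$.

This path yields distinct classes $\cV_{i_0},\ldots,\cV_{i_s}$, $1\leq s\leq k$, all large and not exhausted. The first is $X$-rich, the last is $Y$-rich, and no consecutive pair has a hole. In each class, at least an $\eta/4\geq2\e$ fraction of the cells are unused spare cells. Start from the heads of $X$ in $\cV_{i_0}$. If we can reach an $\e$ fraction of one class, then less than an $\e$ fraction of the next class has no neighbor among the cells reached. By induction we reach an $\e$ fraction of each intermediate class through unused spare cells, and finally a tail of $Y$.
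\end{proof}

Now run depth first search on the chains. If the chain on top of the stack has a link to an unvisited chain, push that chain and mark the spare cells of the link as used. Otherwise pop the top chain and call it finished. If the stack is empty, push any unvisited chain. There are at most $n/(NM)$ chains, so Lemma \ref{linkexists} always applies.

At no time is there a link from a finished chain to an unvisited one. At some time these two sets have equal size, which is therefore less than $z$. The stack then holds all but $2z$ of the chains, and by \eqref{inner} it holds at least $2z$. Apply Lemma \ref{linkexists} to its last $z$ and first $z$ chains. We obtain a cyclic sequence of all but $4z$ chains, joined by disjoint links.

Cells are disjoint and connected, so this gives a cycle of $B$ through all inner segments of these chains. By \eqref{inner} its length is at least $F_K(B)-4\eta n-4zNM\geq F_K(B)-40\eta n$. \qed

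\section{Proof of Theorem \ref{ldp}}
\subsection{Preliminaries}
For a family $\cF$ of graphs on $m$ labelled vertices, $\Pr(\cF)$ means $\Pr(G_{m,p}\in\cF)$. We make two observations.
\begin{enumerate}[{\bf O1}]
\item Given $A,\delta>0$, changing $c$ by a sufficiently small amount changes the probability of any event of probability at least $e^{-An}$ by a factor of at most $e^{\delta n}$. To see this, discard the graphs with more than $Dn$ edges and bound the likelihood ratio. In particular, the theorem of \cite{BC} applies to $G_{m,p}$ whenever $mp$ has a positive limit.
\item If each graph in $\cA$ becomes a graph in $\cA'$ on deleting $s=o(n)$ edges or fewer, then $\Pr(\cA)\leq\Pr(\cA')\sum_{i\leq s}(cn)^i/i!=e^{o(n)}\Pr(\cA')$.
\end{enumerate}

\begin{lemma}\label{local}
If $|V(G_n)|\to\infty$ and $U(G_n)\to\rho$, then $F_K(G_n)/|V(G_n)|$ converges to a limit depending only on $K$ and $\rho$.
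\end{lemma}
\begin{proof}
Isolating the vertices of degree above $\Delta$ preserves local convergence. It changes the ratio by at most $2K+1$ times the proportion of such vertices, which is small for large $\Delta$. So we may assume that degrees are bounded.

Bai, Wu and Yan \cite[proof of Lemma 3.1]{BWY} replace each vertex and edge of $G$ by a fixed weighted gadget, so that the maximum weight of a matching is $F_K(G)$ plus a fixed linear combination of $|V(G)|$ and $|E(G)|$. Nguyen and Onak \cite{NO} show that, for bounded degrees and weights, the maximum weight of a matching per vertex can be estimated to any fixed accuracy from boundedly many random balls of bounded radius. So it converges along locally convergent sequences. Interleaving two sequences shows that the limit depends only on $\rho$.
\end{proof}

To {\em thin} a sequence of families is to pass to a subsequence of $n$, and to subfamilies whose probabilities are smaller by a factor of at most $e^{o(n)}$.

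\begin{lemma}\label{extract}
Let $m/n\to a>0$, and let $\cF_n$ be families of graphs on $m$ vertices with $\Pr(\cF_n)\geq e^{-O(n)}$. After thinning, $U(G)$ converges to some $\rho$, uniformly over $G\in\cF_n$, and $\Pr(\cF_n)\leq e^{-mR_{ca}(\rho)+o(n)}$.
\end{lemma}
\begin{proof}
Take $A$ large and consider the compact set $\{R_{ca}\leq A\}$. For fixed $\delta$, the graphs with $U(G)$ at distance at least $\delta$ from this set form a negligible part of $\cF_n$. So one of finitely many balls of radius $2\delta$, centered in the set, carries a constant fraction of $\cF_n$. Let $\delta\to0$ slowly, and pass to a subsequence along which the centers converge. The last claim is the large deviation upper bound for small closed balls around $\rho$.
\end{proof}

The next lemma is the usual sprinkling step.

\begin{lemma}\label{sprinkle}
For $\eta>0$ there is $K$ such that the following holds. If at most $3n/K$ disjoint paths cover $yn$ vertices of $[n]$, then with probability $1-e^{-\Omega(n)}$ their union with $G_{n,\eta/n}$ has $L\geq(y-7\eta)n$.
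\end{lemma}
\begin{proof}
Let $N=\lceil2/\eta\rceil$, let $M$ be large and let $K\geq3NM/\eta$. Cut the paths into chains of $NM$ vertices, losing at most $\eta n$ vertices. Use the first and last $M$ vertices of a chain as its tail and head, and put $z=\lceil\eta n/(NM)\rceil$. The probability that there are two disjoint sets of $z$ chains with no new edge from a head in the first to a tail in the second is at most $4^{n/(NM)}e^{-\eta^3n/N^2}=e^{-\Omega(n)}$. Now use the search of Section \ref{join}.
\end{proof}

\subsection{The upper tail}\label{uppertail}
For $3\leq s\leq n$, the probability that $G_{n,b/n}$ induces exactly a path on a given $s$-set is at least
\begin{equation}\label{plant}
\tfrac12s!\,(b/n)^{s-1}(1-b/n)^{s^2}.
\end{equation}
The same bound holds for a cycle, up to a polynomial factor. Hence $\Pr(L_{c,n}\geq xn)\geq e^{-O(n)}$ for all $x\leq1$, with an exponent that tends to $0$ with $x$.

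Apply Lemma \ref{extract} to the event $L_{c,n}\geq xn$. Since $F_K\geq L$, the limit has $\lambda(\rho)\geq x$. Therefore $\Pr(L_{c,n}\geq xn)\leq e^{-I^+(x)n+o(n)}$. In particular $I^+$ is bounded, and $I^+(x)\to0$ as $x\to0$.

Conversely, let $\eta<x/10$ and $\lambda(\rho)\geq x-\eta$, with $R_c(\rho)\leq I^+(1)+1$. Take $K$ from Lemma \ref{sprinkle}. With probability at least $e^{-R_c(\rho)n-o(n)}$, the graph $G_{n,p}$ satisfies {\bf P2} and has $F_K\geq(x-2\eta)n$. By \eqref{fewpaths}, adding $G_{n,\eta/n}$ then w.h.p.\ gives a cycle of length at least $(x-9\eta)n$.

If this cycle is shorter than $xn$, choose a set $S$ of at most $9\eta n+1$ other vertices to make up the difference, and add a second copy of $G_{n,\eta/n}$. By \eqref{plant}, with probability $e^{-O(\eta\log(1/\eta))n}$ it contains a path through $S$ that can replace an edge of the cycle. Finally use {\bf O1} to pass from $c+2\eta$ back to $c$. We get
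\[
\Pr(L_{c,n}\geq xn)\geq e^{-(I^+(x-\eta)+\delta)n},
\]
where $\delta\to0$ as $\eta\to0$, uniformly in $x$. Comparison with the upper bound gives $I^+(x-\eta)\leq I^+(x)\leq I^+(x-\eta)+\delta$. So $I^+$ is continuous, and the first formula in (a) holds.

\subsection{Profiles}
Let $\Pi$ be a profile, and let $n_j=a_jn+o(n)$ sum to $n$. Stirling's formula and \eqref{BCrate} give
\begin{equation}\label{count}
\frac{n!}{\prod_jn_j!}\,(1-p)^{\sum_{i<j}n_in_j}\prod_je^{-n_jR_{ca_j}(\rho_j)}=e^{-n\cost(\Pi)+o(n)}.
\end{equation}

\begin{lemma}\label{build}
Fix a neighborhood of each $\rho_j$. With probability at least $e^{-n\cost(\Pi)-o(n)}$, the graph $G=G_{n,p}$ has a vertex partition with $|V_j|=n_j$, with no edges between parts, and with each $U(G[V_j])$ in the given neighborhood.
\end{lemma}
\begin{proof}
Fix a small $\delta>0$. Shrink the neighborhoods so that, in any such partition, at most $\delta n$ vertices of $V_1\cup\cdots\cup V_q$ lie in components of size at most $1/\delta$. By \eqref{count}, the expected number of partitions is at least $e^{-n\cost(\Pi)-o(n)}$.

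A partition of a given graph is determined by the parts that receive the at most $\delta n$ larger components and the at most $\delta n$ vertices just mentioned. So each graph has at most $e^{O(\delta\log(1/\delta))n}$ such partitions. Let $\delta\to0$.
\end{proof}

Part (i) of the next lemma is a converse to Lemma \ref{build}. Part (ii) will give strict monotonicity.

\begin{lemma}\label{decompose}
Let $0\leq x\leq y\leq1$ and $0<\eta<1/10$. Suppose that $\Pr(xn\leq L_{c,n}\leq yn)=e^{-bn+o(n)}$ along a subsequence, with $b<\infty$.
\begin{enumerate}[(i)]
\item Some profile has $\cost(\Pi)\leq b$, $\max(\Pi)\leq y+40\eta$ and $\tot(\Pi)\geq x$.
\item If $b>0$, some profile has $\cost(\Pi)<b$, $\max(\Pi)\leq y+41\eta$ and $\tot(\Pi)\geq x-41\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\cA_n$ be the event in question. Take the largest $s$ such that, after thinning, every $G\in\cA_n$ has a partition into $s$ parts of size at least $\eta n$ with $o(n)$ edges between parts, uniformly in $G$. Clearly $1\leq s\leq1/\eta$. Fix these partitions, and let $B_1,\ldots,B_s$ be the induced subgraphs.

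After further thinning, all the $B_j$ are $(\eta,2\gamma)$-connected for some fixed $\gamma>0$. Otherwise, for every $\gamma$ and all large $n$, at least half of $\cA_n$ by probability would have a part that is not. Letting $\gamma\to0$ slowly would then contradict the choice of $s$.

Take $K$ from Theorem \ref{link} for $\eta,\gamma$ and $A=b+1$, and discard the exceptional graphs. Then
\begin{equation}\label{parts}
F_K(B_j)\leq(y+40\eta)n\qquad\text{for all }j.
\end{equation}
Let $G'=B_1\cup\cdots\cup B_s$. By {\bf O2}, the family $\cA_n'$ of these graphs has probability at least $e^{-bn-o(n)}$. For each $G'$ we remember one $G$ and one partition from which it came.

By Lemma \ref{extract} we may assume that $U(G')\to\rho$ uniformly. Let $Z$ be the union of the components of $G'$ with at most $r_n$ vertices. Here $r_n\to\infty$ so slowly that $|Z|/n$ tends to the mass that $\rho$ gives to finite trees. For every $\delta>0$ there is then a $K'$ such that, for large $n$,
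\begin{equation}\label{dust}
\text{all but $\delta n$ vertices of $Z$ lie in tree components of size at most $K'$.}
\end{equation}

Thin so that the sizes $|V(B_j)\setminus Z|$ depend only on $n$ and converge when divided by $n$. Number the parts so that $j=1$ has the largest limit. Let $V_1,\ldots,V_q$ be those sets $V(B_j)\setminus Z$, $j\geq2$, whose limit is positive. Let $V_0$ be the rest of $[n]$, so that $V_0$ consists of $V(B_1)\cup Z$ and $o(n)$ further vertices. Thin again so that $|V_j|=n_j=a_jn+o(n)$, and so that a fixed longest cycle of $G$ has $x_jn+o(n)$ vertices in $V_j$. Thus $a_j>0$ and $\sum x_j\geq x$.

Let $\cF_j$ be the family of graphs that occur as $G'[V_j]$, relabelled in order. Then
\begin{equation}\label{product}
e^{-bn-o(n)}\leq\frac{n!}{\prod_jn_j!}\,(1-p)^{\sum_{i<j}n_in_j}\prod_j\Pr(\cF_j).
\end{equation}
Apply Lemma \ref{extract} to each $\cF_j$ to get $\rho_j$. For $j\geq1$ all components have more than $r_n$ vertices, so $\Pi=(a_j,\rho_j)$ is a profile. By \eqref{count} its cost is at most $b$.

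The longest cycle of $G$ loses only $o(n)$ edges in $G'$, so $a_j\lambda(\rho_j)\geq x_j$ for all $j$. For $j\geq1$, \eqref{parts} gives $a_j\lambda(\rho_j)\leq y+40\eta$. For $j=0$ and $K'\geq K$ as in \eqref{dust}, we have $F_{K'}(G'[V_0])\leq F_K(B_1)+\delta n+o(n)$. Since $\delta$ is arbitrary, throughout $\cF_0$ we have
\begin{equation}\label{zero}
a_0\lambda(\rho_0)n\leq F_K(B_1)+o(n).
\end{equation}
Together with \eqref{parts}, this proves (i).

(ii) We may assume that $\cost(\Pi)=b>0$. Then \eqref{count} and \eqref{product} force $\Pr(\cF_0)=e^{-n_0R+o(n)}$, where $R=R_{ca_0}(\rho_0)$.

{\bf Case 1: $R>0$.}
Choose $K'$ with $\lambda_{K'}(\rho_0)\leq\lambda(\rho_0)+\eta/2$, and let $t=\min\{\gamma,\eta/(4K),\eta/(4K')\}$. Divide the pairs of vertices of $V_0$ into $r$ nearly equal groups. Take $r$ so large that, with probability at least $1-e^{-(R+1)n_0}$, each group contains at most $tn_0$ edges. Discard the other graphs from $\cF_0$.

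Let $\cF^{(i)}$ consist of the graphs that agree with a member of $\cF_0$ outside group $i$. The Loomis--Whitney inequality for product measures \cite{Fi} says that $\Pr(\cF_0)^{r-1}\leq\prod_i\Pr(\cF^{(i)})$. So some $\cF^{(i)}$ has probability at least $e^{-(1-1/r)n_0R-o(n)}$. Discard the exceptional graphs from it too, and apply Lemma \ref{extract}. We get $\rho_0'$ with $R_{ca_0}(\rho_0')<R$. By \eqref{count}, replacing $\rho_0$ by $\rho_0'$ lowers the cost.

Each remaining graph in $\cF^{(i)}$ comes from one in $\cF_0$ by at most $tn_0$ deletions and $tn_0$ additions of edges. So
\[
\lambda(\rho_0')\leq\lambda_{K'}(\rho_0)+2K't\leq\lambda(\rho_0)+\eta.
\]
Such a graph also contains all but $tn$ edges of the corresponding $B_1$. What remains of $B_1$ is an $(\eta,\gamma)$-connected subgraph of the corresponding $G$, so it has $L\geq F_K(B_1)-2Ktn-40\eta n$. By \eqref{zero}, $a_0\lambda(\rho_0')\geq a_0\lambda(\rho_0)-41\eta$, as required.

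{\bf Case 2: $R=0$.}
Now $\rho_0=\GW_{ca_0}$. As the cost is positive, $q\geq1$. By our numbering, $V(B_1)\setminus Z$ has linear size. So $\rho_0$ gives positive mass to infinite trees, and $ca_0>1$.

Replace the first two entries of $\Pi$ by $(a,\GW_{ca})$ and $(a_0+a_1-a,\rho_1)$. By \eqref{BCrate} the first contributes $a\log a+ca(1-a)/2$ to the cost. The second derivative of the total cost at $a=a_0$ is therefore
\[
\frac1{a_0}-c-\frac{d(\rho_1)/2-1}{a_1}.
\]
This is negative, because a local limit carried by infinite graphs has mean degree at least $2$ \cite[Theorem 6.1]{AL}. So there are values of $a$ arbitrarily close to $a_0$ with smaller cost. Both $\max(\Pi)$ and $\tot(\Pi)$ are continuous in $a$, since $\lambda(\GW_{ca})=f(ca)$ is continuous \cite{BWY}.
\end{proof}

\subsection{The lower tail and the shape of $I$}
The empty graph shows that $\Pr(L_{c,n}\leq xn)\geq e^{-cn/2-o(n)}$. So Lemma \ref{decompose}(i) gives
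\begin{equation}\label{lowup}
\Pr(L_{c,n}\leq xn)\leq e^{-I^-(x+\e')n+o(n)}\qquad\text{for every }\e'>0,
\end{equation}
and $I^-\leq c/2$.

Conversely, take a profile with $\max(\Pi)\leq x+\e$. By Lemma \ref{local}, for large $K$ and small neighborhoods, every part in Lemma \ref{build} has $F_K+2K\leq(x+2\e)n$. Hence
\[
\Pr(L_{c,m}\leq(x+2\e)m)\geq e^{-I^-(x+\e)m-o(m)}.
\]
Take $m=\lfloor xn/(x+2\e)\rfloor$, use {\bf O1} to change the edge probability from $c/m$ to $c/n$, and require the other $n-m$ vertices to be isolated. This gives
\begin{equation}\label{lowlow}
\Pr(L_{c,n}\leq xn)\geq e^{-(I^-(x+\e)+\delta)n},
\end{equation}
where $\delta\to0$ as $\e\to0$, uniformly for $x$ bounded away from $0$. By \eqref{lowup} and \eqref{lowlow}, the monotone function $I^-$ is continuous on $(0,1]$, and the second formula in (a) holds.

The law $\GW_c$ shows that $I^+(x)=0$ for $x\leq f(c)$ and $I^-(x)=0$ for $x\geq f(c)$. For fixed $K$, the ratio $F_K(G_{n,c/n})/n$ deviates from $\lambda_K(\GW_c)$ by any fixed amount with exponentially small probability \cite[Proposition 2.1]{BWY}. So $I^+(x)>0$ for $x>f(c)$. If $x<f(c)$, choose $\eta$ with $f(c-\eta)>x+8\eta$. The same concentration at $c-\eta$, followed by \eqref{fewpaths} and Lemma \ref{sprinkle}, gives $I^-(x)>0$.

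For $0<x<f(c)$, Lemma \ref{decompose}(ii) applied to the interval $[0,x]$ now gives $I^-(x+41\eta)<I^-(x)$ for every small $\eta$. For $x>f(c)$, apply it to $[x,1]$, and put $\rho=\sum a_j\rho_j$ for the resulting profile. Lemma \ref{build} and the upper bound of \cite{BC} give $R_c(\rho)\leq\cost(\Pi)$. Additivity of $F_K$ gives $\lambda(\rho)=\tot(\Pi)$. Hence $I^+(x-41\eta)<I^+(x)$. This proves strict monotonicity, and the formula for intervals follows by subtracting tail probabilities.

Finally, the number of vertices of a longest path is at least $L$, and at most $2K$ plus the value of $F_K$ on its component. These inequalities suffice to carry all four tail bounds over to the longest path. \qed

\section{Proof of Theorem \ref{lp}}
We perturb the linear program and show by switchings that its optimum rounds to a subgraph with few components. P\'osa rotations then merge the components. In this section $c>1$.

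\subsection{Structure of the 2-core}
Let $C_2$ be the 2-core of $G=G_{n,p}$, and let $C$ be its part in the giant component. The {\em kernel} $\cK$ is the multigraph obtained from $C$ by suppressing vertices of degree two. The path of $C$ that corresponds to an edge of $\cK$ is a {\em thread}.

Ding, Lubetzky and Peres \cite{DLP} proved that the giant is contiguous to the following model. Give $n$ vertices independent Poisson degrees, with a random mean that converges to a positive constant, and keep those of degree at least three, conditioned on an even degree sum. A random multigraph with these degrees is the kernel. Its edges receive independent geometric lengths, and independent subcritical Poisson Galton--Watson trees are attached to all vertices.

With standard facts about degrees and small components, this shows that w.h.p.\ $G$ is {\em typical} in the following sense. The maximum degree is $\Delta=o(\log n)$, and there are $\Omega(n)$ isolated vertices. The kernel is non-empty, and threads have length at most $\ell=O(\log n)$. Pendant trees and small components have depth $O(\log n)$. The graph $C_2-C$ consists of cycles with at most $\log n$ vertices in all.

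\begin{lemma}\label{sparse}
There is $\delta>0$ with the following property. Add each pair of vertices of $\cK$ as a new edge, independently with probability at most $1/n$. Then w.h.p.\ every set of $s\leq\delta n$ vertices spans at most $1.005s$ edges.
\end{lemma}
\begin{proof}
Condition on the degrees $d_v$ in the model. W.h.p.\ $\sum d_v=\Omega(n)$ and $\sum e^{d_v}=O(n)$. Let $t=\lfloor1.005s\rfloor+1$. In the configuration model, a set of total degree $d$ spans $t$ edges, old or new, with probability at most $(O(d^2)/n)^t/t!\leq e^d(O(t)/n)^t$. Summing over all $s$-sets gives at most $O(1)^s(s/n)^{t-s}$. As $t-s\geq\max\{1,s/200\}$, the sum over $s\leq\delta n$ is $o(1)$ for small $\delta$.
\end{proof}

\subsection{Extreme points and prices}
We consider more generally the maximum of $\sum\omega_ey_e$ subject to \eqref{LP}. Feasible vectors vanish outside $C_2$, so we work on $C_2$. An {\em option} at a vertex is the empty set or a pair of incident edges. The constraints at $v$ say that $(y_e)_{e\ni v}$ is a convex combination of options.

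A system of {\em prices} splits the weight of each edge $e=uv$ as $\omega_e=\pi_{e,u}+\pi_{e,v}$. An option at $v$ is {\em best} if its total price at $v$ is maximal. By linear programming duality, the optimum equals the minimum, over all systems of prices, of the sum over $v$ of the price of a best option. A feasible $y$ and a system $\pi$ are both optimal exactly when $y$ is a combination of best options at every vertex. In that case every representation of $y$ uses only best options.

The next lemma is an analogue of Balinski's half-integrality theorem for matchings \cite{Bal}.

\begin{lemma}\label{half}
At an extreme point $y$, the edges with $0<y_e<1$ have $y_e=1/2$ and form vertex disjoint cycles. A vertex of such a cycle either meets no other edge with $y_e>0$, or meets exactly one, which has $y_e=1$. Each cycle has an odd number of vertices of the second kind.
\end{lemma}
\begin{proof}
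By \eqref{LP}, a vertex that meets a fractional edge meets at least two. Its tight constraints impose at most one equation on the fractional coordinates. Indeed, if its sum is $2$, this is the only equation. If not, then $2y_e=\sum y_{e'}$ holds for two edges only when no other edge is positive, and then the two equations coincide.

So there are at most as many fractional edges as vertices meeting them, and they form disjoint cycles. Consecutive edges satisfy $y_e=y_{e'}$ at a vertex of the first kind, and $y_e+y_{e'}=1$ at a vertex of the second kind. This system has a unique solution only if the second kind occurs an odd number of times. The solution is then $1/2$.
\end{proof}

We call these cycles {\em half-cycles}, and their two kinds of vertices {\em light} and {\em heavy}. An edge with $y_e=1$ is {\em full}.

\begin{lemma}\label{prices}
If $G$ is typical and $|\omega_e-1|\leq n^{-3}$ for all $e$, then there are optimal prices with $|\pi_{e,v}|\leq\log^4n$ throughout $C_2$.
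\end{lemma}
\begin{proof}
On $C_2-C$ split the weights equally. On $C$ take any optimal $y,\pi$, and put $\sigma_{e,v}=\pi_{e,v}-\omega_e/2$. For $t>0$, call $e=uv$ a {\em $t$-arc} from $u$ to $v$ if $\sigma_{e,u}\geq t$. Let $Y(t)\leq n$ be the sum of $y_e$ over all $t$-arcs.

Let $t\geq3$ be such that no $|\sigma_{e,v}|$ lies within $n^{-2}$ of $t$. Every unit interval contains such a value. Let $P_t$ be the set of vertices at which one edge is an outgoing $t$-arc and all others are incoming $t$-arcs. Let $S_t$ be the set of all other vertices with an outgoing $t$-arc. Counting $t$-arcs by their two ends gives
\begin{equation}\label{arcs}
\sum_{v\in P_t}(\deg_C(v)-1)\leq\#\{t\text{-arcs}\}\leq|P_t|+\Delta|S_t|.
\end{equation}
So $P_t$ contains at most $\Delta|S_t|$ kernel vertices.

A best option has non-negative price. If it contains an incoming $t$-arc, its other edge is therefore an outgoing $(t-2)$-arc. At a vertex of $S_t$, every best option contains an outgoing $t$-arc and no incoming one. Summing over vertices,
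\begin{equation}\label{flow}
|S_t|\leq Y(t-2)-Y(t).
\end{equation}

Follow a $(t+2\ell)$-arc with $y_e>0$ to the end of its thread, along which $y$ is constant. We enter a kernel vertex $v$ by a $(t+2)$-arc that lies in a best option. The edges outside this option have no larger price at $v$, so $v\in P_t$. The incoming $t$-arcs at $v$ have total $y$-value at most $1$. Hence
\[
Y(t+2\ell)\leq\ell\Delta|S_t|\leq\ell\Delta\big(Y(t-2)-Y(t+2\ell)\big).
\]
So $Y$ shrinks by a factor $1+1/(\ell\Delta)$ whenever its argument grows by $2\ell+3$. Thus $Y(t-2)<1$ for some such $t=O(\ell^2\Delta\log n)=o(\log^4n)$.

For this $t$, \eqref{flow} gives $S_t=\emptyset$, and equality holds in \eqref{arcs}. So all vertices of $P_t$ have degree two, and all $t$-arcs have both ends in $P_t$. As $C$ is connected and is not a cycle, there are no $t$-arcs.
\end{proof}

\subsection{Switching arguments}
Let $\theta=n^{-4}$ and $\omega_e=1+\theta\xi_e$, where the $\xi_e$, one for each pair of vertices, are independent with density $e^{-|\xi|}/2$. Almost surely the optimum $y$ is unique, and so is an extreme point. Call $(G,\xi)$ {\em good} if $G$ is typical and all $|\xi_e|\leq3\log n$. This holds w.h.p. A {\em flag} is a pair $(e,u)$ with $u\in e$.

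\begin{lemma}\label{fewhalf}
W.h.p.\ there are at most $\log^7n$ half-cycles.
\end{lemma}
\begin{proof}
On a half-cycle, the two prices at a heavy vertex are equal and the two at a light vertex sum to zero. There is an odd number of heavy vertices, so these equations determine the prices:
\[
\pi_{e,u}=\tfrac12\sum_{e'}\pm\omega_{e'},
\]
where $e'$ runs over the half-cycle and $e$ has sign $+$.

Call a flag on a half-cycle {\em central} if its price is within $3\theta\log n$ of $\frac12\mathbb Z$. If $(G,\xi)$ is good, then every half-cycle has a central flag. To see this, orient the cycle and let $b_i=\frac12\sum\pm\xi_{e'}$ be the coefficient of $\theta$ at the first flag of the $i$th edge $e_i$. Then $b_{i+1}=\pm(b_i-\xi_{e_i})$, with the minus sign at heavy vertices. If all $|b_i|>3\log n$, the sign of $b_i$ would change an odd number of times around the cycle.

The {\em type} of a central flag is $\lfloor\pi_{e,u}/\theta\rfloor$. By Lemma \ref{prices}, a good pair has at most $Q=O(\log^5n)$ types.

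Take central flags $(e_j,u_j)$, $j\in\mathbb Z_3$, of the same type on three different half-cycles, where $e_j=u_jv_j$ and no $u_jv_{j+1}$ is an edge. A {\em switching} replaces the $e_j$ by edges $e_j'=u_jv_{j+1}$ of weight $\pi_{e_j,u_j}+\pi_{e_{j+1},v_{j+1}}$. Every vertex keeps its prices and its values of $y$. So the switched vector is optimal for the new weighted graph, and its three half-cycles have merged into one.

For fixed $G$, $y$ and flags, the map from old to new edge weights is affine. We have $\omega_{e_j'}=(\omega_{e_j}+\omega_{e_{j+1}})/2$ plus a function of the unchanged weights, so the Jacobian is $1/4$. Also $|\xi_{e_j'}-\xi_{e_{j+1}}|<1$, and the number of edges is unchanged. Thus the switching lowers the probability of any set of weighted graphs by a factor of at most $4e^3$.

Suppose that there are $m$ half-cycles, and that the three chosen ones have $N_1,N_2,N_3$ central flags. Give the switching the mass $1/(mN_1N_2N_3)$. To reverse it we choose the merged cycle, the flag $(e_1',u_1)$ among its $N$ central flags, and the numbers $N_j$. So the total mass arriving at any weighted graph is at most
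\[
\max_{N\leq2n}\ N\sum_{N_1+N_2+N_3=N}\frac1{N_1N_2N_3}=O(\log^2n).
\]

Now let $(G,\xi)$ be good, with $m>\log^7n$. Let each half-cycle share one unit equally among its central flags, and let $m_\kappa$ be the amount received by type $\kappa$. Each chosen flag excludes an amount $O(\Delta)$ from later choices. By convexity, the total mass leaving is at least
\[
\frac1m\sum_\kappa(m_\kappa-O(\Delta))_+^3\geq\frac Qm\left(\frac mQ-O(\Delta)\right)^3=\Omega(\log^4n).
\]
Comparing expectations, such pairs have probability $O(\log^{-2}n)$.
\end{proof}

We round $y$ to a subgraph $H$, keeping all full edges. On each half-cycle, drop both edges at the heavy vertex with the smallest label. Then go around the cycle, keeping exactly one edge at each other heavy vertex, and both or neither at each light vertex. This is consistent by parity.

Every vertex now has a best option, except for one vertex of degree one on each half-cycle. By Lemmas \ref{prices} and \ref{fewhalf}, w.h.p.\ $H$ is a disjoint union of cycles and at most $\log^7n$ paths, with
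\begin{equation}\label{sizeH}
|E(H)|\geq\Lambda(G)-O(\log^{11}n).
\end{equation}
Every cycle of $H$ contains a full edge.

\begin{lemma}\label{fewcycles}
W.h.p.\ $H$ has at most $\log^7n$ cycles.
\end{lemma}
\begin{proof}
Fix $\xi$ with all $|\xi_e|\leq3\log n$, such that every graph on $[n]$ has a unique optimum. Let $G$ be typical, with prices from Lemma \ref{prices}. We now use the flags of full edges on cycles of $H$, with type $\lfloor2\pi_{e,u}\rfloor$. There are $Q=O(\log^4n)$ types.

Take flags $(uv,u)$ and $(u'v',u')$ of the same type on different cycles, and two isolated vertices $i,i'$. Form $G'$ by replacing the two edges with the paths $uiv'$ and $u'i'v$. Keep all prices at the old vertices. The two prices at $i$ then sum to at least $1/2-o(1)$, and the same holds at $i'$.

So the switched vector is optimal for $G'$, and all four new edges are full in every optimum. Every optimum thus comes from a feasible vector for $G$ in which $uv$ and $u'v'$ are full, and so it is the switched vector. The half-cycles are unchanged. Hence the rounded graph for $G'$ is $H$ with the two cycles merged. Also $\Pr(G')\geq p^2\Pr(G)$.

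Suppose that $H$ has $m$ cycles, and that the two chosen ones have $N_1,N_2$ flags. Give the switching the mass $1/(mN_1N_2)$. It is reversed by choosing the merged cycle, the flag $(ui,u)$ and $N_1$. So the mass arriving at any $G'$ is at most
\[
\max_{N\leq2n}\ (N+4)\sum_{N_1+N_2=N}\frac1{N_1N_2}=O(\log n).
\]
If $m>\log^7n$, then as before the mass leaving $G$ is $\Omega(n^2)\cdot\frac Qm(\frac mQ-1)^2=\Omega(n^2\log^3n)$. Such graphs therefore have probability $O(\log^{-2}n)$.
\end{proof}

\subsection{P\'osa rotations}
We use the rotations of \cite{Po}, but allow each one to discard a bounded number of edges.

\begin{lemma}\label{posa}
Let $\Gamma$ be a multigraph on at most $n$ vertices with minimum degree at least three, in which every set of $s\leq\delta n$ vertices spans at most $1.005s$ edges. Let $P$ be a path with at least $64$ vertices that starts at $a$, and let $T$ be a vertex set disjoint from $P$. Consider paths from $a$ that contain all but $O(\log n)$ edges of $P$. Either one of them meets $T$ exactly in its last vertex, or those that avoid $T$ have at least $\delta n/33$ different endpoints.
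\end{lemma}
\begin{proof}
At level $j$ we construct $2^j$ disjoint paths of $32$ vertices, called {\em ends}. Each end $S$ is the final part of a path $P_S$ from $a$ that avoids $T$ and omits at most $32j$ edges of $P$.

We maintain a set $Z$ that contains all ends, all vertices of the $P_S$ outside $P$, and both vertices of each omitted edge. It is a union of {\em pieces}. A piece is a path with at most $65$ vertices that is either a subpath of $P$ or disjoint from $P$. Initially the pieces are $a$ and the last $32$ vertices of $P$, the latter being the end of level $0$. Let $Z^+$ be obtained from $Z$ by extending each piece on $P$ by $32$ vertices in both directions, as far as $P$ allows.

Let $X$ be the union of the ends of level $j$. Let $R$ be the set of vertices outside $V(P)\cup Z\cup T$ that can be reached from $X$ through such vertices. Each vertex of $X\cup R$ is the endpoint of a path obtained by truncating some $P_S$ inside $S$ and continuing through $R$. So we are done if an edge joins $X\cup R$ to $T$. Otherwise we create ends of level $j+1$ one at a time, updating $Z$ and $R$.

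{\bf Case a:} Some such path has $32$ vertices in $R$. Its first $32$ vertices in $R$ form a new end and a new piece.

{\bf Case b:} Case a fails, and an edge joins $X\cup R$ to a vertex $w\in V(P)\setminus Z^+$. The $65$ vertices of $P$ centered at $w$ avoid $Z$, so they form a subpath of the truncated $P_S$. Add the edge and rotate with pivot $w$. The last $32$ vertices of the new path lie among these $65$, and form a new end. The $65$ vertices and the part of the path in $R$ become pieces.

When there are $2^{j+1}$ new ends we move to the next level. The process gets stuck at some $j\leq\log_2n$. There are then fewer than $2^{j+3}=|X|/4$ pieces, so $|Z^+|\leq33|X|$.

All edges at $X\cup R$ now lie inside $W=Z^+\cup R$. In $\Gamma[W]$ the vertices of $X\cup R$ have degree at least three. All other vertices have degree at least two, apart from a total deficit of at most two for each extended piece. Hence
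\[
2|E(\Gamma[W])|\geq2|W|+|X|/2+|R|\geq(2+1/66)|W|.
\]
So $|W|>\delta n$, and $|X\cup R|\geq\delta n/33$.
\end{proof}

\subsection{Merging the components}
Write $G$ as the union of independent random graphs $G_0,G_1,\ldots,G_r$. Here $r=\lceil4\log^8n\rceil$, and $G_1,\ldots,G_r$ have edge probability $n^{-2}\log n$. W.h.p.\ these have $O(\log^9n)$ edges in all. The law of $G_0$ is within $o(1)$ of that of $G$ in total variation, so the preceding lemmas apply to $G_0$.

Take $H$ and $\cK$ for $G_0$. Discard the part of $H$ outside $C$, open its cycles, and trim its paths to end at kernel vertices. At a cost of $O(\log^8n)$ edges we get at most $2\log^7n$ disjoint paths of $\cK$. Let $P$ be the longest, and let $T$ be the vertex set of the others. By \eqref{sizeH} and \cite{AKS}, $P$ has $n^{1-o(1)}$ vertices. Let $\Gamma$ be $\cK$ together with the edges between kernel vertices in those $G_i$ that have been exposed. We repeat the following round.

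Apply Lemma \ref{posa} to $P$, and then to each resulting path with its new endpoint fixed. If some path reaches $T$, continue it along the larger part of the path that it hits. Otherwise there are $\Omega(n^2)$ pairs that would close a cycle avoiding $T$, and the next $G_i$ contains one with probability $1-n^{-\Omega(1)}$. If $T$ is empty we stop. If not, the connected graph $\cK$ has a path from the cycle to $T$, and we open the cycle and continue as before. In either case we update $P$ and $T$.

Each round but the last at least halves one of the other paths, so there are at most $r$ rounds. Each loses $O(\log n)$ edges of $\Gamma$, and so $O(\log^2n)$ edges of $G$. By Lemma \ref{sparse} and \eqref{sizeH}, w.h.p.\ we finish with a cycle of $G$ of length at least $\Lambda(G_0)-O(\log^{11}n)$.

It remains to compare $\Lambda(G_0)$ with $\Lambda(G)$. Take the prices of Lemma \ref{prices} for $G_0$ with unit weights. Root the forest outside the 2-core at the 2-core, and root tree components arbitrarily. Give the edge from a vertex of depth $h$ to its parent the price $\log^4n+h$ at that vertex, and so $1-\log^4n-h$ at the parent. No option that uses such an edge has positive price. The dual value is thus still $\Lambda(G_0)$, and all prices are $O(\log^4n)$. Now split each edge of $G-G_0$ equally. Each raises the dual value by $O(\log^4n)$, so $\Lambda(G)\leq\Lambda(G_0)+O(\log^{13}n)$.

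The proof is constructive. Given $G$, we sample $G_0,\ldots,G_r$ from their conditional law, solve the perturbed program, round, and run the greedy search of Lemma \ref{posa}. There are at most $3^{|E(G)|}$ extreme points, so w.h.p.\ their values differ pairwise by at least $e^{-O(n)}$. It therefore suffices to sample $O(n)$ bits of each $\xi_e$. \qed

\section{Summary and open problems}
We have found the exponential rate of every linear deviation of $L_{c,n}$, for every $c>0$, and have determined $L_{c,n}$ up to a polylogarithmic error for every $c>1$.

Our formula for $I$ is an infinite dimensional variational problem, and we have not solved it in closed form. It would be good to know when an optimal profile needs more than one part. The exponent $13$ is an artifact of the proof, and we do not know the true order of $\Lambda-L$. We have not proved a central limit theorem for $1<c<20$, although by Theorem \ref{lp} it would be enough to prove one for $\Lambda$.

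\end{document}
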